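# Twisted Lines and Imaginaries over Free Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the theory of nonabelian free groups weakly eliminates imaginaries, without parameters, in one explicit family of sorts. We also show that the sorts in Sela's elimination theorem do not suffice, that no finite collection of sorts suffices, and that weak elimination in our sorts cannot be upgraded to full elimination.

The solution of Tarski's problems came with a description of the definable sets in a nonabelian free group ([Se6], [KM1]), and Sela went on to prove that the common theory $T$ of these groups is stable [Se8]. The next objects to describe are the imaginaries, that is, the classes of definable equivalence relations. A collection of sorts eliminates imaginaries *weakly* if each imaginary $e$ is definable over the elements of these sorts that are algebraic over $e$. It does so *geometrically* if $e$ is merely algebraic over those elements.

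Such a theorem for free and torsion-free hyperbolic groups is the main statement of [Se9]. Its first version used conjugacy classes, cosets and double cosets, and is quoted in that form in [PPST] and [Sk]. Following examples of Guirardel, the current version adds generalized double cosets and generalized conjugated double cosets ([Se9], theorems 4.4 and 4.5).

The enlarged list is still too short. Call the centralizer of a nontrivial element a *line*. Given lines $C,L_1,L_2$, identify $(L_1,L_2)$ with $(zL_1z^{-1},z^{-1}L_2z)$ for all $z\in C$. Sela's relations twist elements and keep the relative position of the lines fixed, whereas this relation twists the lines themselves. Allowing any number of lines leads to the *twist sorts* of definition 3.1. We prove the following.

1. $T$ weakly eliminates imaginaries in the twist sorts, without parameters (theorem 5.5).
2. The sorts of [Se9] do not eliminate imaginaries, even geometrically and with constants (theorem 3.3). So theorem 4.4 of [Se9] is false as stated.
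3. No finite collection of sorts of $T^{eq}$ eliminates imaginaries, even geometrically (corollary 5.6).
4. The twist sorts do not give full elimination (proposition 3.4). As always, adding sorts for finite sets turns weak elimination into full elimination.

We treat free groups only. We do not prove the corrected statement for other torsion-free hyperbolic groups.

Our proof uses no result of [Se9]. Its model-theoretic inputs are quantifier elimination, in the form given in [KM2], and the stability and equationality theorems of [Se8]. The plan of separating variables is Sela's, and so are the shortening argument and the use of generic points of surfaces ([Se1]–[Se3]). In place of envelopes and the sieve procedure, we show that independent models generate an amalgam that contains the witnesses needed by quantifier elimination. This is related to problem 4.2 of [Pi].

The paper is organized as follows. Section 1 shows that a solution of a system of equations can be moved by an automorphism into a prescribed subgroup, unless it degenerates. Section 2 shows how to keep a negated Diophantine condition while doing so. Section 3 introduces the twist sorts and proves the negative results. Section 4 separates variables over a model, and section 5 descends from models to imaginaries.

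## §1. Rational Paths and Short Solutions

Let $F$ be a finitely generated nonabelian free group. A *nonstandard model* is the group $F^*$ of an elementary extension of the standard set-theoretic universe. In it, word lengths, powers $c^k$ and *internal* automorphisms make sense. We write $\langle c\rangle^*$ for the group of internal powers of $c$. Our monster model $\mathbb M$ is a highly saturated nonstandard model. Types, algebraic closure and independence always refer to the language of groups.

Lines are malnormal and elementarily equivalent to $\mathbb Z$. A *line of* a subgroup $N$ is the full ambient centralizer of a nontrivial element of $N$. We write $N^+$ for the group generated by $N$ and its lines.

*Positive* means positive existential. A *basic formula* has the form
$$\exists z\,\big(U(x,z)=1\wedge\neg D(x,z)\big),$$
with $U$ a system of equations and $D$ positive. We call $z$ a *witness*. A subgroup $P$ is *closed* if every true basic formula with parameters in $P$ has a witness in $P$. Positive formulas are then absolute for $P$.

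**Theorem 1.1.**

1. ([KM2], §2) Every formula is equivalent to a Boolean combination of basic formulas with constants from $F$.
2. ([Se8]) $T$ is stable. Intersections of instances of a positive formula satisfy the descending chain condition.
3. ([Se6], [KM1]) $F$ is an elementary subgroup of $F*F_n$.

Given a length $\lambda$, the points of the Cayley tree within $O(\lambda)$ of a base point, taken modulo $o(\lambda)$, form an $\mathbb R$-tree, the *tree at scale $\lambda$*. Actions on it have trivial tripod stabilizers and abelian arc stabilizers, and are superstable [Se1]. A compact surface with boundary is *non-exceptional* if $\chi\le-2$ or it is a one-holed torus. We use the following standard facts.

**Theorem 1.2.**

1. ([Se1]) Finitely generated subgroups of $\mathbb M$ (limit groups) are finitely presented, and their abelian subgroups are finitely generated. Every sequence of proper epimorphisms between them is finite.
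2. ([Gu]) Consider a minimal action as above of a group that is finitely generated relative to finitely many elliptic subgroups. If the group does not split freely relative to them, the tree is a graph of actions of simplicial, axial and surface type.
3. ([LP], [Gu]) An action of a finitely presented group on an $\mathbb R$-tree receives a morphism from a geometric action, to which a given finite subtree and given finitely many incidences lift. A geometric tree has a transverse covering by arcs and indecomposable subtrees.
4. ([RS], [Se1]) Suppose that the segment of a generator crosses an axial component, a surface component, or an edge with nontrivial stabilizer. Then an automorphism supported there shortens this segment and lengthens that of no other generator. For an edge, it is an internal power of a Dehn twist.
5. ([GL]) Let $G$ be a limit group, one-ended relative to a finitely generated nonabelian subgroup $H$. In its JSJ splitting $H$ lies in a rigid vertex group. A line of $G$ that meets $H$ lies in that group or is an abelian vertex group. Each element of the group $\mathrm{Aut}(G;H)$ of automorphisms fixing $H$ pointwise is a product of boundedly many factors of the following kinds:
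   - members of a fixed finite set;
   - powers of finitely many Dehn twists;
   - automorphisms of an abelian vertex group $A$ that fix the isolator $A_0$ of its incident edge groups;
   - mapping classes of non-exceptional surface vertices.
6. ([Se1], §5) A homomorphism from a non-exceptional surface group to a limit group, with nonabelian image and nontrivial boundary values, can be made injective on any finite set by precomposing with a mapping class.

We call the internal automorphisms of the last three kinds in (5) *elementary*. We also use the following fact constantly.

$(*)$ Two elements commute if their axes overlap in more than the sum of their translation lengths.

For the rest of this section, $\mathbf G_0$ is a nonstandard model and $\mathbf G=\mathbf G_0^{\mathcal U}$ is an ultrapower of it. Elements of $\mathbf G_0$ are *constant*. Let $\Delta_0\le\mathbf G_0$ consist of the elements whose length lies in a given initial segment that is closed under addition, possibly $\{0\}$. Put $\Delta=\Delta_0^{\mathcal U}$. Its elements and their lengths are *small*. Let $X$ be the Cayley tree of $\mathbf G$ with small distances collapsed. Its base point $o$ has stabilizer $\Delta$.

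Lines of $\mathbf G_0$ are called *constant*, and lines of $\Delta$ are called *small*. A small line is *exotic* if it is not $\Delta$-conjugate to a constant line. Put $P=\langle\mathbf G_0^+,\Delta^+\rangle$.

Let $\tilde P$ be the abstract group generated by $\mathbf G_0$, $\Delta$ and their lines. Its relations identify common elements, and express conjugation of constant lines by $\mathbf G_0$ and of small lines by $\Delta$.

A *piece* is an element $u$, or its segment $[o,uo]$, of one of three kinds:

- (a) $u$ is constant;
- (b) $u=tg$, where $g$ is constant and $t$ lies in a constant line whose axis contains $o$ and $go$;
- (c) $u$ lies in an exotic line.

Elements of $\Delta$ are called *joints*.

**Lemma 1.3.** The map $\tilde P\to P$ is an isomorphism. The set $Po$ is closed under medians. The segment between any two of its points is a finite concatenation of $P$-translates of pieces.

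*Proof.* Every element of $\tilde P$ is a product of pieces and joints. In $\tilde P$, a degenerate piece is a joint, and a piece of kind (b) with constant endpoint is a constant times a joint. Call a product *taut* if its path in $X$ does not backtrack.

We show that two taut products can be rewritten in $\tilde P$ as $wv'$ and $wu'$, where $v',u'$ are taut and have no common germ. This proves the lemma: the branch point is $wo$, every element has a taut form by induction, and a taut product containing a nondegenerate piece moves $o$.

Suppose that the first pieces $v$ and $su$ share a germ, where $s=(s_j)$ is a joint. If $s$ carries a constant germ to a constant germ, then the small elements $s_js_k^{-1}$ fix the latter germ for almost all $j,k$, and they commute by $(*)$. So $s=as_0$, where $s_0$ is constant and $a$ is trivial or lies in a constant line whose axis contains the germ. For the same reason, the germ of an exotic axis is not a $\Delta$-translate of a constant germ.

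Hence, if $v$ or $u$ is of kind (c), then $v$ and $su$ lie along the same exotic axis, and we cancel the shorter one. Otherwise we absorb $s_0$ into $u$. If $a\ne1$, then either $au$ is of kind (b), or $u$ leaves the axis of $a$ at a constant point $go$. In the latter case we replace $au$ by the two pieces $ag$ and $g^{-1}u$.

Now there is no joint, and each of $v,u$ lies along a constant segment or a constant half-axis. If they lie along the same axis, we cancel the shorter one. Otherwise the two supports have a constant common part $[o,go]$. If both pieces contain it, we factor out $g$. If the shorter piece ends at a constant point, we factor out that constant.

In the remaining case, say $v$ is of kind (b) and ends at a nonconstant point inside $[o,go]$. Then $[o,go]$ contains infinitely many periods of the line of $v$. By $(*)$, $u$ cannot also end at a nonconstant point inside it, so $u$ contains $[o,go]$. We cancel $v$ and replace $u$ by the two pieces $v^{-1}g$ and $g^{-1}u$.

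It remains to check termination. A breakpoint is created only at a point where a path leaves a constant axis that it has been following. Suppose that the cancellation reaches such a point in the interior of a piece of the other path. It can continue only if that piece leaves the same axis there, with the same germ. Then only a constant is factored out, and nothing is created.

Reaching an original breakpoint creates at most two new ones. Reaching a created breakpoint in both paths creates at most one. So the total weight decreases if original breakpoints have weight $3$ and created ones have weight $1$. ∎

**Lemma 1.4.** Suppose that $\lambda$ is not small, and that $I,J$ are $P$-translates of pieces of length $O(\lambda)$. If $g\in\mathbf G$ and $gI\cap J$ has length comparable to $\lambda$, then $g\in P$.

*Proof.* We may assume that $I,J$ are pieces. Each is either constant, or *periodic*, meaning that it lies on the axis of a constant or small line of period $o(\lambda)$. Write $g=(g_j)$.

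Suppose that both are constant. Fix the direction of the overlap and round its position to a finite grid. For almost all $j,k$, the element $g_k^{-1}g_j$ moves a fixed constant segment along itself by less than a tenth of its length. These elements commute, so $g$ is a constant times an element of a constant line.

Suppose that $I$ is periodic, with line $C$. If $J$ is constant, the same rounding and $(*)$ show that $gCg^{-1}$ is a constant line. If $J$ is periodic, then $gCg^{-1}$ is its line.

So it suffices to see that an element that conjugates a constant or small line to another such line lies in $P$. For two constant lines, $g_k^{-1}g_j$ belongs to the first line. Two conjugate small lines are conjugate by a small element. A constant line of small period is conjugate to a small line by a constant. ∎

**Lemma 1.5.** Let $1\ne p\in P$, and write $\ell$ for translation length.

1. If $z\in C(p)$ and $\ell(z)\le\ell(p)$, then $z\in P$. Hence $C(p)=\langle p\rangle^*C_P(p)$.
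2. If $gPg^{-1}\cap C(p)\ne1$, then $g\in\langle p\rangle^*P$.

*Proof.* The median $y$ of $p^{-1}o,o,po$ lies in $Po$ and on the axis of $p$. If $\ell(p)$ is small, then $p$ is $P$-conjugate into $\Delta$, and $C(p)\subset P$. Otherwise $[y,py]$ is a finite concatenation of translated pieces, and (1) follows from lemma 1.4.

For (2), apply (1) to whichever of the two commuting elements has smaller translation length. This gives $1\ne v\in C(p)\cap P$ with $g^{-1}vg\in P$. If $\ell(v)$ is small, then $g\in P$ by the last paragraph of the previous proof. Otherwise multiply $g$ by an internal power of $v$, so that the two fundamental segments overlap in at least half their length, and apply lemma 1.4. ∎

**Theorem 1.6.** Let $G$ be a limit group, one-ended relative to a finitely generated nonabelian subgroup $H$. Let $f:G\to\mathbf G$ be injective, with $f(H)\subset P$. Then there is an internal $\alpha\in\mathrm{Aut}(G;H)$ such that $f\alpha$ is not injective or has image in $P$.

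*Proof.* We modify $f$ by internal automorphisms, and stop if it ceases to be injective. A *frame* for $E\le G$ is a coset $gP$ with $f(E)\subset gPg^{-1}$.

We maintain a splitting of $G$ with finitely generated vertex and edge groups, in which every edge joins a *settled* vertex to an *open* one. Settled vertices are equivariantly assigned frames, and $H$ lies in a settled vertex with frame $P$. We begin with $G=H*_HG$. We always pass to the subtree spanned by the orbit of the vertex of $H$. By one-endedness, all edge groups are nontrivial, and an open vertex group $K$ does not split freely relative to its family $\mathcal E$ of incident edge groups. Each $E\in\mathcal E$ inherits a frame $g_EP$ from the adjacent settled vertex.

Automorphisms of $K$ that act by conjugation on each member of $\mathcal E$ extend to $G$. These automorphisms, and twists around edges with abelian group, act on the other vertex groups by conjugation. We transport the frames accordingly. When all the frames around an open vertex coincide and form a frame for $K$, we merge it with its neighbours. When no open vertex remains, $f(G)\subset P$.

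*Suppose that $K$ is abelian.* Take $u\ne1$ in an edge group, and normalize that frame to be $P$. By lemma 1.5(2), twisting the other edges by internal powers of $u$ makes all the frames equal to $P$. By lemma 1.5(1), the isolator $K_0$ of the edge groups then maps into $P$. Multiplying a basis of a complement of $K_0$ by internal powers of $u$ puts all of $f(K)$ in $P$, and we merge.

*Suppose that $K$ is nonabelian.* Minimize $\lambda=\sum_s d(x,f(s)x)$, the sum being over a generating set of $K$. The minimum is taken over all points $x$ and all internal automorphisms of $K$ as above. If $\lambda$ is small, then $f(K)\subset g\Delta g^{-1}$ for some $g$. Lemma 1.5(2) shows that all the frames equal $gP$, and we merge. Otherwise $K$ acts nontrivially on the tree $\mathcal T$ at scale $\lambda$ based at $x$.

For each $E\in\mathcal E$ that is not elliptic in $\mathcal T$, we choose $y_E\in g_EPo$ within $O(\lambda)$ of $x$. If $E$ is nonabelian, project $g_Eo$ to the axes of two noncommuting elements of $E$. The projections lie in $g_EPo$, and by $(*)$ one of them is close enough to $x$. If $E$ is abelian, project to its axis and twist the edge to bring the projection close to $x$.

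Take a geometric tree $\mathcal T'\to\mathcal T$ to which the following lift: the generator segments at $x$, the generator segments of each such $E$ at $y_E$, and fixed points of the elliptic members of $\mathcal E$. Let $Y_E\subset\mathcal T'$ be the union of the $E$-translates of the segments at $y_E$. By lemmas 1.3 and 1.4, if $kY_E\cap k'Y_{E'}$ is nondegenerate, then $f(k)g_EP=f(k')g_{E'}P$.

Group the translates $kY_E$ into *classes*, under the equivalence relation generated by nondegenerate overlap. Each class has a frame, and this is a frame for its stabilizer. An indecomposable component that overlaps a class is contained in that class. After subdividing the arcs, we obtain a transverse covering of $\mathcal T'$ by classes, uncovered arcs and uncovered indecomposable subtrees. The family $\mathcal E$ is elliptic in its skeleton.

No uncovered part meets the minimal subtree in a nondegenerate segment. Indeed, an uncovered arc there with trivial stabilizer would split $K$ freely relative to $\mathcal E$. In an indecomposable component all arcs have the same stabilizer, which is abelian and normal in the stabilizer of the component. So by theorem 1.2(2) an uncovered component is axial or of surface type. In all the remaining cases theorem 1.2(4) shortens the generators in $\mathcal T'$, and hence in $\mathcal T$. This contradicts minimality.

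Thus $K$ splits with two kinds of vertices: classes, which we declare settled, and points of $\mathcal T'$, which we declare open. Since $K$ is finitely presented, we may resolve this splitting by one with finitely generated vertex and edge groups [Du]. Refine the splitting of $G$ accordingly. Attach each elliptic $E$ to a point vertex. Attach each other $E$ to its class, and merge, since the frames agree.

Finally we bound the depth of the recursion. The new open vertex groups have size $o(\lambda)$. Some $E$ contains an element of translation length comparable to $\lambda$, and later steps do not change this length. So a recursion of depth $d$ produces one homomorphism with $d$ orders of magnitude of translation lengths.

Embed $F$ in $SL_2(\mathbb Q_p)$ as a Schottky group, so that translation length is comparable to minus the valuation of the trace. If $G$ has $r$ generators, its traces lie in a field of transcendence degree at most $3r$. Abhyankar's inequality gives $d\le3r+1$. ∎

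When $\Delta$ is trivial, $P=\mathbf G_0^+$. Lemma 1.3 then says that $P$ is obtained from $\mathbf G_0$ by amalgamating one line from each conjugacy class along its constant points. Any tuple of $\mathbb M$ can be realized, over a nonstandard model $Q$, in an ultrapower of $Q$. We may therefore apply these results to $Q^+$.

## §2. Density

Automorphisms preserve equations, but they need not preserve a condition $\neg D$. We show here that $\neg D$ can always be recovered by a further *standard* automorphism. Throughout, $H$ is finitely generated and contains a copy of $F$, on which all homomorphisms are the identity.

**Lemma 2.1.** Let $V$ be a variety over $F$, and let $D$ be positive. Then $V$ is a finite union of $F$-definable sets $V_i$ with the following properties. Each $V_i$ has a finite set of $F$-points such that an instance of $D$ containing them contains $V_i$. If finitely many instances cover $V_i$, then one of them contains it.

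*Proof.* The instances of $D$ generate a Noetherian topology on $V$. Let the $V_i$ be its irreducible components. They are $F$-definable because $F$ is a model. Suppose that an instance contains $V_i(F)$. The intersection of its conjugates over $F$ is a finite intersection, so it is $F$-definable. It has the same $F$-points as the instance, so it contains $V_i$. Compactness gives the finite set. ∎

The next statement is a uniform version, for positive formulas, of the purity of centralizers proved in [BS]. We identify conjugate lines with one another. A *linear coset* in $\prod C_i^{d_i}$ is a coset of a product of images of integer matrices.

**Proposition 2.2.** A subset of a product of lines that is defined by a positive formula is a finite union of linear cosets. The number of cosets and the matrices are bounded in terms of the formula.

*Proof.* Let $Q$ be a nonstandard model containing the parameters. Let $f:G\to Q^{\mathcal U}$, where $G$ is a limit group and $f(H)\subset Q$. Suppose that the elements $c_i\in H$ name pairwise nonconjugate lines $C_i$, and put $A_i=C_G(c_i)$. We claim that the tuple $(f|_{A_i})$ lies in a $Q$-definable linear coset, all of whose points extend to homomorphisms of $G$ that agree with $f$ on $H$. The proposition follows from the claim by compactness.

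Images and preimages of linear cosets under integer matrices are linear cosets. By induction on quotients, we may therefore assume that $f$ is injective and that $G$ is one-ended relative to $H$.

Suppose that $f(G)\subset Q^+$. The points of $Q$ in a line form a pure subgroup. So, together with the finitely many other elements of that line that occur, they generate a group $C_Q\oplus\mathbb Z^r$. By lemma 1.3 the values on $\mathbb Z^r$ can be changed arbitrarily, which gives the coset.

In general, theorem 1.6 and induction give the claim for some $f\alpha$. A standard automorphism does not affect the claim. An elementary one fixes $A_i$ pointwise, unless $A_i$ is an abelian vertex group. In that case it fixes $(A_i)_0$, and the values on a complement of $(A_i)_0$ can be changed arbitrarily. So the claim passes to $f$. ∎

A linear coset has finite index or satisfies a nontrivial linear equation. Finitely many cosets of the second kind cannot cover a grid. With compactness this gives the following.

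**Corollary 2.3.** For each positive formula there is an $N$ with the following properties. Let $\tau K$ be a coset of the group of $N$-th powers in a product of lines.

1. If finitely many instances cover $\tau K$, then one of them contains it.
2. Choose a nontrivial element $c_i$ in each factor. An instance that contains $\tau\cdot(c_i^{Nk_i})_i$ for all standard $k_i$ contains $\tau K$. A fixed finite set of exponents suffices.

In particular, consider a nontrivial subgroup of a line that meets every class modulo $n$-th powers, for every $n$. An example is the set of points of a model in one of its lines. Such a subgroup is *dense*: a positive condition that holds on a translate of a product of such subgroups holds on the whole product of lines.

We turn to surfaces. Let $\Sigma$ be non-exceptional, with fundamental group $S$, and fix nontrivial boundary values $c_1,\dots,c_b$. A *solution* is a tuple $x=(x_i,a_j)$, with $a_1=1$, that satisfies the surface relation $R(x_i)\prod a_jc_ja_j^{-1}=1$. It defines a homomorphism on $S$, and is called abelian if the image is. Mapping classes act on solutions.

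**Lemma 2.4.** Let $x_0$ be a nonabelian solution, and let $w$ be a finite tuple. There is a solution $x^\sharp$ such that, for every positive $D(x)$ with parameters $c,w$:

1. if $D$ holds on the standard orbit of $x_0$, then $D(x^\sharp)$;
2. if $D(x^\sharp)$, then $D$ holds for all solutions.

*Proof.* Let $\mathcal O$ be the type-definable set of solutions that satisfy (1). It is invariant under standard mapping classes. By corollary 2.3 it is also invariant under internal powers of Dehn twists. By theorem 1.2(6) it contains a solution that is injective on $S$.

Twist such a solution along a multicurve, with generic, very large exponents that are divisible by every standard integer. By proposition 2.2, every positive formula over $c,w$ that failed before still fails. At the new top scale, $S$ acts on the tree dual to the multicurve, and we may prescribe the weights.

Let $\Sigma\to\Sigma'$ be a covering of degree $d\ge2$, with group $S'>S$. We claim that some such twist does not extend to $S'$. Use a maximal system of disjoint two-sided curves that are not peripheral and do not bound Möbius bands, with distinct weights. If the twisted solution extends, then $S'$ acts on the dual tree and preserves each $S$-orbit of edges. The vertex groups of $S$ have rank $2$, so they do not grow in $S'$. It follows that $d=2$ and that $S'$ inverts every edge.

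If $\Sigma$ contains a one-holed torus or Klein bottle, choose the system so that its dual graph has a loop. An element inverting that edge would lie in $S$, which is impossible. Otherwise the dual graph is a tree. So it is a single edge, the deck transformation exchanges its two sides, and $\Sigma$ is a four-holed sphere. No permutation of four boundary components exchanges the halves of all three partitions into pairs. A suitable choice of the curve therefore proves the claim.

Extendability to $S'$ is a positive condition. By compactness, some injective member of $\mathcal O$ extends to no $S'$. Twist it along $\varphi^n(\gamma)$, where $\varphi$ is pseudo-Anosov, and use saturation. We obtain $x^\sharp\in\mathcal O$, still extending to no $S'$, and a scale $\lambda$ with the following properties: $x^\sharp$ has length $O(\lambda)$, the tuples $c,w$ have length $o(\lambda)$, and $S$ acts at scale $\lambda$ on the tree $\mathcal T_\varphi$ dual to the attracting lamination.

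Suppose that $D(x^\sharp)$ holds. Choose its existential witness with maximal kernel, and let $G'$ be the limit group that it generates with $x^\sharp,c,w$. Then $G'$ is one-ended relative to $\langle x^\sharp,c,w\rangle$, and all internal translates of the witness are injective on $G'$. A shortest translate has length $O(\lambda)$, by theorem 1.2(2) and (4).

The group $G'$ is also one-ended relative to $H_0=\langle c,w\rangle$. Indeed, in a free splitting relative to $H_0$, the group $S$ fixes the vertex of $H_0$, and so do the $a_j$.

Hence the tree of $G'$ at scale $\lambda$ is a graph of actions. The indecomposable tree $\mathcal T_\varphi$ lies in a surface component. The group $S$ has finite index in the group of that component, since finitely generated subgroups of infinite index act discretely. By non-extendability the index is $1$.

Collapse everything except the translates of $\mathcal T_\varphi$. This presents $G'$ as a group containing $H_0$, with the surface $\Sigma$ glued to it along $c_1,\dots,c_b$ by the letters $a_j$. Every solution therefore extends to $G'$ without changing $H_0$. This proves (2). ∎

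**Lemma 2.5.** If there are both an abelian and a nonabelian solution, then some nonabelian solution is not injective on $S$.

*Proof.* We show that some nonabelian solution kills a nontrivial simple closed curve. There are finitely many topological types of curves, so this is a first-order statement and we may work in $F$. Suppose that it fails. The boundary values are conjugate to powers $c^{k_j}$, $k_j\neq0$, of a cyclically reduced element $c$ that is not a proper power.

Suppose that $\Sigma$ contains a one-holed torus. Modify the abelian solution by sending that torus onto a cyclic group that does not commute with the rest. This kills the boundary of the torus, a contradiction. So $\Sigma$ contains no one-holed torus.

Represent a nonabelian solution by a map to the rose, and lift the boundary to the circle of $c$. Extend this lift over a maximal family of disjoint, nonparallel essential arcs. If all the complementary pieces were discs, annuli or Möbius bands, the solution would be abelian. So some piece $\Sigma_1$ has negative Euler characteristic, nonzero boundary exponents $k'_j$, and no essential arc over which the lift extends.

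We recall the inequality $-\chi(\Sigma_1)\ge\sum|k_j'|$ of Duncan and Howie [DH], with its proof by stackings [LW]. A stacking lifts the circle of $c$ to an embedding in the product of the rose with $\mathbb R$. Cut $\Sigma_1$ along the preimages of the midpoints of the edges. No simple closed curve is killed, so we obtain discs. Each cutting arc joins distinct points of the circle, an upper one and a lower one.

In each period the boundary passes through a highest and a lowest strand, so it switches between upper and lower at least twice. A disc with $v$ corners has a highest and a lowest corner, so it accounts for at most $v-2$ switches. Therefore $2\sum|k'_j|\le\sum(v-2)=-2\chi(\Sigma_1)$.

As there is no one-holed torus, both $\Sigma_1$ and $\Sigma$ must be Klein bottles with holes, the remaining pieces are planar, and every $k'_j=\pm1$. The abelian solution shows that $\sum k_j$ is even, so $\Sigma_1$ has an even number of holes. Hence $\sum\pm k_j=0$ for some choice of signs.

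Cut $\Sigma$ along a nonseparating two-sided curve that realizes these signs. Kill the curve, send the resulting sphere into $\langle c\rangle$, and send the stable letter outside $\langle c\rangle$. This is a contradiction. ∎

**Proposition 2.6.** Let $G$ be a limit group, one-ended relative to $H$. Let $\alpha$ be elementary, and let $D(g,w)$ be a positive condition on homomorphisms $g:G\to\mathbb M$. There are a positive condition "$g$ is degenerate", a definable family $\mathfrak F(g)$ of homomorphisms that agree with $g$ on $H$, and a finite set $\mathcal B\subset\mathrm{Aut}(G;H)$ with $g\mathcal B\subset\mathfrak F(g)$, such that:

1. if $g$ is nondegenerate, an instance of $D$ that contains $g\mathcal B$ contains $\mathfrak F(g)$;
2. if $g$ is nondegenerate and finitely many instances cover $\mathfrak F(g)$, then one of them contains it;
3. if $f:G\to\mathbf G$ and $h:\mathbf G\to\mathbb M$ are homomorphisms with $hf$ injective, then $hf\in\mathfrak F(g)$ for a nondegenerate $g$ that either equals $hf\alpha$ or is not injective. If $h$ is an inclusion, then $g=f\alpha$.

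*Proof.* Suppose that $\alpha$ is a twist by a power of $c$, or an automorphism of an abelian vertex group $A$. In the second case choose $1\ne c\in A_0$. Call $g$ degenerate if $g(c)=1$. Take $N$ from corollary 2.3, and a standard $\beta_0$ congruent to $\alpha^{-1}$ modulo $N$. Let $\mathfrak F(g)$ consist of the modifications of $g\beta_0$ by $N$-th powers in $C(g(c))$, along the edge or on a basis of $A/A_0$. Corollary 2.3 gives (1) and (2). Part (3) holds with $g=hf\alpha$, because $h$ preserves $N$-th powers.

Suppose that $\alpha$ is a mapping class. Call $g$ degenerate if it kills a boundary component or is abelian on the surface. Let $\mathfrak F(g)$ be obtained by substituting arbitrary solutions with the same boundary values. Lemma 2.4 and compactness give (1) and (2). For (3), take $g=hf\alpha$ if this is nonabelian on the surface, and use lemma 2.5 otherwise. ∎

**Theorem 2.7.** Let $G$ be a limit group, and let $f:G\to\mathbf G$ satisfy $f(H)\subset P$. Let $h:\mathbf G\to\mathbb M$ be a homomorphism such that $hf$ fails a positive condition $D$. Assume that every homomorphism that agrees with $hf$ on $H$ and fails $D$ is injective. Then some $f':G\to P$ agrees with $f$ on $H$ and has $hf'$ failing $D$.

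*Proof.* The group $G$ is one-ended relative to $H$. Otherwise, by lemma 2.1, we could send a free factor into $F\subset H$ while still failing $D$, and the result would not be injective.

Take $\alpha$ from theorem 1.6, and factor it into standard and elementary automorphisms $\alpha_1,\dots,\alpha_s$. Put $g_i=hf\alpha_1\cdots\alpha_i$. We show by induction that $g_i\beta$ fails $D$ for some standard $\beta$, so that $g_i$ is injective.

A standard factor causes no difficulty. For an elementary factor $\alpha_{i+1}$, apply proposition 2.6 to the condition $D(\,\cdot\,\beta)$. It gives a $g$ that has a standard translate failing $D$. So $g$ is injective, and hence $g=g_{i+1}$.

Thus $f\alpha$ is injective, so it has image in $P$. Take $f'=f\alpha\beta$. ∎

**Corollary 2.8.** A nonstandard model $Q$ (possibly a standard free group), together with any $Q$-conjugation invariant family of its lines, generates a closed subgroup.

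*Proof.* Choose a witness with maximal kernel. Theorem 2.7, with $\Delta$ trivial and $h$ an inclusion, gives a witness in $Q^+$. By lemma 1.3 and density, its letters from the unwanted lines can be replaced by points of $Q$. ∎

We also need a form of Sela's bound on the number of families of solutions [Se3].

**Proposition 2.9.** Let $V$ be a variety over a nonstandard model $Q$. Let $\mathcal Z$ be a $Q$-internal finite family of instances of a positive formula that covers $V(Q)$. Then each point of $V(\mathbb M)$ lies in an instance from $\mathcal Z$ whose parameters belong to $Q$.

*Proof.* View the point as $f:G\to Q^{\mathcal U}$, and induct on quotients of $G$, for all covers at once. We may assume that $f$ is injective. The irreducibility statements in 2.1, 2.3 and 2.6 hold for finite covers in $F$, so they hold for internal covers in $Q$.

Suppose that $G=G_1*G_2$, with $H\subset G_1$ and $G_2\ne1$. Take the set $V_i$ of lemma 2.1 that contains $f|_{G_2}$. Replace each instance by the condition that it holds at the finitely many test points of $V_i$. These conditions cover the homomorphisms of $G_1$, and induction applies.

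Suppose that $f(G)\subset Q^+$. As in proposition 2.2, $f$ lies in a family parametrized by a product of lines. The class of $f$ modulo $N$ is defined over $Q$, and is contained in one instance from $\mathcal Z$.

Otherwise, by theorem 1.6, it suffices to pass the conclusion from $f\alpha$ to an injective $f$, for $\alpha$ elementary. Replace each instance $D$ by $\bigwedge_{\beta\in\mathcal B}D(\,\cdot\,\beta)$, and add the condition "degenerate". By 2.6(2) this is again a cover. The homomorphism $f\alpha$ is nondegenerate, so it satisfies one of the new instances with parameters in $Q$. Conclude by 2.6(1) and (3). ∎

## §3. The Twist Imaginaries

For a line $C$, written additively, let $\mathbb L_C$ be the abelian group generated by $C$ and by symbols $[\ell]$, one for each line $\ell\neq C$, subject to
$$[z\ell z^{-1}]=z+[\ell]\qquad(z\in C).$$
Conjugation by an element of $C$ acts trivially on the elements of total degree $0$ in the symbols.

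**Definition 3.1.** Let $p,q,m\ge0$. Consider tuples $(C,z;\ell_1,\dots,\ell_{p+q})$, where $C$ and the $\ell_i\ne C$ are lines and $z\in C$. Put $\varepsilon_i=1$ for $i\le p$ and $\varepsilon_i=-1$ for $i>p$. Declare $(C,z;\ell)\sim(C,z';\ell')$ if there are $w,z_1,\dots,z_{p+q}\in C$ with
$$\ell_i'=z_i\ell_iz_i^{-1},\qquad z=z'w^m\prod z_i^{\varepsilon_i}.$$
The quotient is the *based twist sort* $S_{p,q,m}$. The quotient of $S_{p,p,m}$ by conjugation is the *unbased twist sort* $\bar S_{p,m}$.

Thus an element of $S_{p,q,m}$ records $C$, the $C$-conjugacy classes of the $\ell_i$, and the element $z+\sum\varepsilon_i[\ell_i]$ of $\mathbb L_C/mC$. The twist sorts code nontrivial elements, lines, and the conjugacy classes of elements, of lines, and of pairs of lines.

We recall the sorts of [Se9], definitions 2.7 and 2.9. A *generalized double coset* relation is defined on tuples $(u,y)$, with each $y_i\ne1$, by a tuple of words $x(z,u)$. Each $z$-variable ranges over one of the lines $C(y_i)$. Two tuples $(u,y)$ and $(\hat u,\hat y)$ are equivalent if they have the same lines, and for each $z$ there is a $\hat z$ with $x(z,u)=x(\hat z,\hat u)$.

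In the *conjugated* version, a tuple consists of blocks $(u^m,y^m)$. One asks for elements $g_m,\hat g_m$ that conjugate the lines of each block of the two tuples to the lines of $y^1$, so that the conjugated blocks satisfy the same condition. Here $g_1=1$. Our argument applies whether or not one also requires $\hat g_1=1$.

Name the elements of $F$ by constants. Fix $1\ne c\in F$ and $n\ge2$. In the model $F*\langle l_1,\dots,l_n\rangle$ put $L_i=C(l_i)$, and let
$$e_n=(C(c),1;L_1,\dots,L_n)/\!\sim\ \in S_{n,0,0}.$$
By lemma 1.3 and corollary 2.8, the group $W=F^+*L_1*\dots*L_n$ is closed. By theorem 1.1(1), its automorphisms over $F$ are elementary maps.

Let $\tau_i$ conjugate $L_i$ by $c$ and fix the other factors. The groups $\mathrm{Aut}(L_i)$ and the elements $\tau_i\tau_j^{-1}$ fix $e_n$. Let $\Gamma$ be the group that they generate. The $\tau_1$-orbit of $e_n$ is infinite. Every element of $\mathrm{acl}^{eq}(e_n)$ is represented in $F*\langle l_1,\dots,l_n\rangle$ and has finite $\Gamma$-orbit.

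For a finite $Y\subset L_i\setminus1$, each finite index subgroup of $\mathrm{Aut}(L_i)$ contains a $\theta$ with $\theta Y\cap Y=\emptyset$. To see this, take a divisible subgroup of $L_i$ that is independent of $Y$. Use the maps $\mathrm{id}+\delta$, where $\delta$ maps $L_i$ into that subgroup and kills it. These maps form a divisible group.

**Lemma 3.2.** Suppose that a tuple of lines of $W$ has a conjugacy class with finite $\Gamma$-orbit. Then, after conjugation and for a single index $j$, each of its lines is a line of $F^+$ or an $F^+$-conjugate of $L_j$. A line that itself has finite $\Gamma$-orbit is a line of $F^+$.

*Proof.* Since $W$ is closed, conjugacy of such tuples can be tested in $W$. The $L_i$-syllables of a hyperbolic cyclic word are invariants of its conjugacy class. So are those of the double coset that gives the relative position of two elliptic lines. By the preceding remark, no such syllables occur.

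After conjugation, all the lines therefore lie in $F^+$ or have the form $gL_ig^{-1}$ with $g\in F^+$. If two indices $i\ne j$ occurred, a power of $\tau_i\tau_j^{-1}$ would change their relative position from $\gamma$ to $c^{-k}\gamma c^{-k}$, and these elements are distinct for distinct $k$. For the last assertion, add two distinct lines of $F$ to the tuple, and note that $gL_jg^{-1}$ has infinite orbit. ∎

**Theorem 3.3.**

1. The imaginary $e_2$ is not algebraic over the real elements, conjugacy classes, generalized double cosets and generalized conjugated double cosets that belong to $\mathrm{acl}^{eq}(e_2)$.
2. The imaginary $e_n$ is not algebraic over the elements of $\mathrm{acl}^{eq}(e_n)$ in the twist sorts with fewer than $n$ lines $\ell_i$.

*Proof.* It suffices to show that each of the elements in question is fixed by some $\tau_j$. It then has finite $\tau_1$-orbit, whereas $e_n$ does not.

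(1) Real elements and conjugacy classes with finite $\Gamma$-orbit come from $F^+$, by the syllable argument. Let $(u,y)$ represent one of the other classes. By lemma 3.2 we may conjugate its blocks so that all the lines $C(y_i)$ lie in $F^+*L_1$, say. If the class determines the lines themselves, they already lie in $F^+$, and the first block need not be conjugated.

Let $Y$ be the set of nontrivial products of boundedly many $L_2$-syllables of $u$, the bound being given by the words $x$. Choose $\theta\in\mathrm{Aut}(L_2)$ that fixes the class and satisfies $\theta Y\cap Y=\emptyset$. Then $(u,y)\sim(\theta u,y)$. The conjugators $g,\hat g$ for this equivalence normalize the lines, so they lie in $F^+*L_1$.

In each equation $x(z,u^g)=x(\hat z,(\theta u)^{\hat g})$, the $L_2$-syllables on the left belong to $Y$ and those on the right belong to $\theta Y$. Hence there are none, and $x(z,u^g)$ is fixed by $\tau_2$ for every $z$. This gives $x(z,u^g)=x(z,(\tau_2u)^g)$. So $\tau_2$ fixes the class.

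(2) Consider the class of $(C,z;\ell_1,\dots,\ell_r)$ with $r<n$. By lemma 3.2, $C$ is a line of $F^+$ or equals some $L_j$, after a conjugation in the unbased case. Each pair $(C,\ell_i)$ is conjugate into some $F^+*L_{j(i)}$. As free factors are malnormal, the pair lies in that factor. So some $L_j$ is not involved, and $\tau_j$ fixes the tuple. ∎

**Proposition 3.4.** The twist sorts do not fully eliminate imaginaries.

*Proof.* Let $a,b,c$ be a basis of $F_3$, and let $e$ code the set $\{(a,b,c),(b,c,a),(c,a,b)\}$. The cyclic permutation of the basis fixes $e$. It fixes no line of $F_3$, because it has order $3$ and fixes no nontrivial element. So all the elements of twist sorts in $\mathrm{dcl}(e)$ are unbased, and hence invariant under inner automorphisms. But $e$ is not. ∎

## §4. Separating the Variables over a Model

Let $(\mathcal V,\mathcal V')$ consist of the standard universe and an $\aleph_1$-saturated elementary extension of it. Take an $\aleph_1$-saturated elementary extension of this pair, and let $M\prec M^\sharp$ be its two free groups. Then $M$ consists of the elements of $M^\sharp$ whose lengths lie in an initial segment. We call a model *good* if it is isomorphic to such an $M$. Every small set is contained in a good model.

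**Lemma 4.1.** Let $M$ be good. Let $b$ be a countable tuple in $\mathbb M$ that satisfies a countable system of equations over $M$. Then the system has a solution $b^*$ in $M^\sharp$, and there is a homomorphism $h:M^\sharp\to\mathbb M$, fixing $M$, with $h(b^*)=b$.

*Proof.* It suffices that every positive formula over $M$ that is true of $b^*$ be true of $b$. By stability, for each positive $D$ the set $\Sigma_D=\{w\in M:\neg D(b,w)\}$ is definable in $M$. So we have countably many conditions in the language of the pair, and it suffices to satisfy finitely many of them. These involve one variety $V$ and, after combining formulas, one $D$.

By proposition 2.9, no internal finite family of instances with parameters in $\Sigma_D$ covers $V(M)$. In the pair $(\mathcal V,\mathcal V')$, this property gives a point of $V$ outside all these instances, by saturation. That implication transfers to $(M,M^\sharp)$. ∎

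**Theorem 4.2.** Let $N_1,N_2$ be models that contain a good model $M$ and are independent over it.

1. The natural map $N_1^+*_{M^+}N_2^+\to\mathbb M$ is injective.
2. Consider a true basic formula whose parameters are words in finitely many letters from $N_1^+$ and $N_2^+$. It has a witness in $\langle N_1'^+,N_2'^+\rangle$, where $N_1',N_2'$ are independent extensions of $M$ and $N_i'^+$ contains the letters from $N_i^+$.
3. The group $\langle N_1,N_2\rangle$ is closed.

*Proof.* Write the letters in terms of tuples $n_i\in N_i$ and a tuple $\tau$ of elements of lines named by the $n_i$. Include a basis of $F\subset M$ in $n_2$. Choose a witness $z$ with maximal kernel. Put $H=\langle n_1,n_2,\tau\rangle$ and $G=\langle H,z\rangle$.

Choose a countable $M_0\prec M$ over which $(n_1,n_2,\tau,z)$ is independent from $M$. Choose a Morley sequence $(m_j,\tau_j,z_j)_{j\in\mathbb N}$ in the strong type of $(n_1,\tau,z)$ over $M_0n_2$, with $m_j\in M$. This is possible because $M$ is $\aleph_1$-saturated and $n_1$ is independent from $n_2$ over $M_0$. The ultralimit of the sequence has the same type over $Mn_2$ as $(n_1,\tau,z)$, and we identify the two.

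Apply lemma 4.1 to $(n_2,(\tau_j,z_j)_j)$, with the relations of $G$ for each $j$. Take $\mathbf G_0=M^\sharp$ and $\Delta_0=M$ in section 1. The lifted sequences define $f:G\to\mathbf G$. It sends $n_1$ to a small tuple, $n_2$ to a constant tuple, and $\tau$ into constant or small lines. So $f(H)\subset P$. The homomorphism $h$ passes to the ultrapower, and $hf$ is the given embedding of $G$.

Let $N_1'=M^{\mathcal U}$, and let $N_2'$ be a good model that contains $h(M^\sharp)$. These are independent over $M$, because the type of $N_1'$ over $N_2'$ is finitely satisfiable in $M$. The map $h$ sends $\Delta^+$ into $N_1'^+$ and $\mathbf G_0^+$ into $N_2'^+$. A line that is both constant and small is a line of $M$. So, by the presentation in lemma 1.3, $h|_P$ factors through $N_1'^+*_{M^+}N_2'^+$.

Theorem 2.7 now gives (2). Moreover, every relation among the letters holds in $P$, and hence in this amalgam. So a nonempty reduced word cannot be trivial in $\mathbb M$, which gives (1).

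For (3), start with the witness from (2). For each line $C$ that occurs in it, up to conjugacy in the $N_i'$, let $\Lambda$ be the subgroup generated by its points in $N_1'$ and $N_2'$. This subgroup is pure. Indeed, if $C$ is a line of $M$, then $M$ meets every class modulo $n$-th powers, so an $n$-th power in $\Lambda$ is a product of $n$-th powers from the two sides. Otherwise $\Lambda$ comes from a single model.

Thus $\Lambda$ and the letters from $C$ generate $\Lambda\oplus\mathbb Z^r$. By (1) and lemma 1.3, changing the values on $\mathbb Z^r$ preserves the equations. By density we can choose these values in $\Lambda$ and keep $\neg D$.

The witness is now a word in tuples $n_1'\supset n_1$ and $n_2'\supset n_2$ that are independent over $M$. By definability of types over $M$, we can replace first $n_1'$ by a tuple of $N_1$, and then $n_2'$ by a tuple of $N_2$. ∎

**Corollary 4.3.** Let $N_1,\dots,N_n$ be models, and let $M_k\subset N_{k-1}\cap N_k$ be good models. Suppose that $N_k$ is independent from $N_1\cdots N_{k-1}$ over $M_k$ for each $k\geq2$. Then $\langle N_1,\dots,N_n\rangle$ is closed, and
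$$\langle N_1^+,\dots,N_n^+\rangle=N_1^+*_{M_2^+}N_2^+*\cdots*_{M_n^+}N_n^+ .$$

*Proof.* Choose a model $Q\supset N_1\cdots N_{n-1}$ that is independent from $N_n$ over $M_n$. The second assertion follows by induction from 4.2(1).

For the first, 4.2(3) gives a witness that is a word in $q\in Q$ and $r\in N_n$. We include the relevant parameters in $q$ and $r$. Let $\chi(q,r)$ say that this word is a witness. By stability, on $Q$ the formula $\chi(\,\cdot\,,r)$ is equivalent to a positive Boolean combination of formulas $\chi(\,\cdot\,,m)$ with $m\in M_n$. Each conjunction of these consists of equations and a negated positive formula. By induction, $q$ can be taken in $\langle N_1,\dots,N_{n-1}\rangle$. ∎

## §5. Canonical Parameters

Fix an imaginary $e$. Put $A=\mathrm{acl}^{eq}(e)$, and let $B$ be the part of $A$ in the twist sorts. In this section all models are good and contain $A$ in their imaginary sorts.

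Let $\mathcal G$ be the graph whose vertices are the lines with conjugacy class in $A$. Two distinct lines are adjacent if the conjugacy class of the pair is in $A$. A component of $\mathcal G$ has *type $Q$* if it contains a $Q^+$-conjugate of a line of the model $Q$.

Every neighbour of a line $C$ of $Q$ is a $C$-conjugate of a line of $Q$. So all the vertices and edges of a component of type $Q$ are $Q^+$-conjugates of lines and of pairs of lines of $Q$. Since only the identity normalizes two distinct lines, the stabilizer of such a component lies in $Q^+$. Every component has a conjugate of type $Q$.

**Lemma 5.1.** Let $M,M'$ be independent over $A$, and let $E\ne1$ be a finitely generated subgroup of $M^+\cap tM'^+t^{-1}$. Then $E$ stabilizes a component of $\mathcal G$. If $t=1$, the component can be chosen to contain a line that belongs to $A$.

*Proof.* Let $\epsilon$ be the conjugacy class of a generating tuple of $E$, or the tuple itself if $t=1$. Choose $M_1$ independent from $MM'Et$ over $A$. Then $M$ and $M'$ are independent over $M_1$.

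By 4.2(2) we may take the conjugator in an amalgam over $M_1^+$. There $E$ fixes two vertices, and hence an edge. So $\epsilon$ is represented in $M_1^+$. When $t=1$ this follows directly from 4.2(1).

Take a copy $M_2$ of $M_1$ over $A\epsilon$, independent from $M_1$ over $A\epsilon$. Take a model $N\supset M_1M_2$ that is independent from $\epsilon$ over $A$. For $i=1,2$, represent $\epsilon$ by words in $M_i$ and in line letters that are independent from $N$ over $M_i$. The Bass–Serre tree of the group generated by $M_i$ and these letters then embeds in the tree of $N^+$. The vertices of the latter are the cosets of $N$ and the $N^+$-conjugates of lines of $N$. The two representatives of $\epsilon$ are conjugate in $N^+$, since $N^+$ is closed.

Suppose that $E$ is not elliptic. Any two lines at distance $2$ in its minimal subtree form a pair whose class is represented in both $M_1$ and $M_2$. This class lies in $A$. So all the lines of this subtree lie in one component, which $E$ preserves.

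If $E$ is elliptic and abelian, it lies in a line whose class is represented in both models, and it preserves that line. If $E$ is elliptic and nonabelian, then $\epsilon\in A$, and $E$ preserves the component of $C(u)$ for any $1\ne u\in E$.

When $t=1$, use instead the subtree spanned by the orbit of the base vertex. If this subtree is a point, then $\epsilon\in A$. Otherwise it contains a line adjacent to the base vertex. That line is a line of both $M_1$ and $M_2$, so it belongs to $A$. ∎

Given a system $U(x,y,z)=1$, choose a finite triangulated complex $Y$ that presents it. The $x$-loops are based at one vertex and the $y$-loops at another, and a *base edge* joins these vertices. Solutions correspond to flat labellings of $Y$ in which the base edge has label $1$.

**Proposition 5.2.** Let $a,b$ be independent over $A$, and let $\varphi(a,b)$ be a true basic formula. There are models $Q_L\ni a$ and $Q_R\ni b$, independent over $A$, and a witness of the following form.

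1. The complex $Y$ is cut into regions by finitely many two-sided tracks. Each region is labelled in $Q_L^+$ or in $Q_R^+$. The region of $a$ is on the left and the region of $b$ is on the right.
2. Each track has a conjugator $t$, which carries the image $E_-$ of its fundamental group on one side to the image $E_+$ on the other.
3. If $E_-\ne1$, then $E_\pm$ stabilize components $\mathfrak C_\pm$, of the types of the adjacent regions, with $t\mathfrak C_-=\mathfrak C_+$. If $E_-=1$, then $t\in Q_R$.
4. The base edge crosses exactly one track, and both of its halves have label $1$. For this track $t=1$, and if $E_-\ne1$ its component contains a line in $A$.

*Proof.* Build a chain as in corollary 4.3, with $M_k,M_{k+1}\subset N_k$ independent over $A$. Then $N_1\cdots N_{k-1}$ and $N_{k+1}\cdots N_n$ are independent over $A$. By stationarity we may arrange that $a\in M_1$ and $b\in M_{n+1}$. Take a witness in $\langle N_1,\dots,N_n\rangle$.

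Map the universal cover of $Y$ equivariantly to the Bass–Serre tree of the chain, as in [Du]. Send the vertices to vertices of types $1$ and $n$, and send the base edge to the fundamental segment. Each triangle maps to a tripod. If $n$ is large in terms of $Y$, there is a $k$ such that no vertex and no tripod centre has type $k-1$, $k$ or $k+1$.

Cut $Y$ along the preimage of the vertices of type $k$. The resulting tracks are two-sided, because the groups $M_i^+$ are closed and so contain the roots of their elements. Choose models $Q_L\supset N_1\cdots N_{k-1}$ and $Q_R\supset N_{k+1}\cdots N_n$ that are independent over $A$. This gives (1), (2) and the first part of (4).

By the choice of $k$, the group of each track fixes a segment that continues on both sides to vertices of type $k\pm2$. So it fixes an edge of type $M_i^+$ and an edge of type $M_{i+1}^+$, for some $i$. Lemma 5.1 applies, and it applies with $t=1$ to the base track.

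For any other track with $E_-\ne1$, conjugate the invariant component to one of the type $Q$ of the adjacent region. The corresponding conjugate of $E_-$ lies in $Q^+$. Since $Q^+$ is closed, the same conjugation of $E_-$ is realized in $Q^+$. This gives $\mathfrak C_-$, and similarly $\mathfrak C_+$. It also gives an element $t_0$ that conjugates $E_-$ as $t$ does and satisfies $t_0\mathfrak C_-=\mathfrak C_+$.

If $E_-$ is nonabelian, then $t=t_0$. Otherwise $t\in t_0C(E_-)$, and any element of this coset gives a solution. The centralizer of $E_-$ in $Q^+$ is a whole line or a pure cyclic subgroup, so it is dense. We can therefore take $t\in t_0C_{Q^+}(E_-)$ and keep $\neg D$. Translating $\mathfrak C_-$ accordingly gives (3).

If $E_-=1$, then $t$ is unconstrained, and lemma 2.1 lets us take it in a copy of $F$ in $Q_R$. ∎

**Proposition 5.3.** Let $a,b$ be independent over $A$, let $\sigma\in\mathrm{Aut}(\mathbb M/B)$, and let $D$ be positive. Then $D(a,b)$ implies $D(\sigma a,b)$.

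*Proof.* We may assume that $D$ is Diophantine, and take a solution as in proposition 5.2.

For each conjugacy class of lines $C$ that lies in $A$, let $V$ be the subgroup of $\mathbb L_C$ formed by the elements of degree $0$ that involve only neighbours of $C$ in $\mathcal G$. This group does not depend on the representative $C$. There is one exception to this definition. If the base track has nontrivial group, then for the line $C\in A$ of 5.2(4) we allow all degrees, using that representative.

Let $V_L,V_R\le V$ be the elements represented in $Q_L$ and $Q_R$. By independence, $V_L\cap V_R$ is coded in $B$. Each $v\in V$ has its class modulo $mC$ coded in $B$, because $C/mC$ is finite. So $\sigma v-v$ lies in the divisible group $C^0=\bigcap_m mC$.

Hence there is a homomorphism $\delta:V\to C^0$ that equals $\sigma-\mathrm{id}$ on $V_L$ and vanishes on $V_R$. Put $\rho_0=\mathrm{id}+\delta$.

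Define $\rho_L:Q_L^+\to\mathbb M$ to be $\sigma$ on $Q_L$ and on the lines whose class is not in $A$. On any other line $C$, let it be $\rho_0$ followed by conjugation onto $\sigma C$. These definitions agree on $C\cap Q_L$, so $\rho_L$ is a homomorphism by lemma 1.3. Define $\rho_R$ in the same way, with the identity in place of $\sigma$.

On a component of type $Q_L$, define
$$\Phi(qCq^{-1})=\rho_L(q)\,\sigma(C)\,\rho_L(q)^{-1},$$
and similarly on a component of type $Q_R$. The map $\Phi$ is equivariant and preserves the conjugacy classes of adjacent pairs. On the groups $V$ it induces $\rho_0$.

Two maps on a component that preserve the classes of adjacent pairs and induce $\rho_0$ differ by a conjugation. Indeed, conjugate them so that they agree on one edge. If they agree on $C$ and on one neighbour $\ell$, then the value of $[\ell']-[\ell]$ forces them to agree on every neighbour $\ell'$.

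For each track with $E_-\ne1$ we thus obtain a $t'$ with $\Phi\circ t=t'\circ\Phi$ on $\mathfrak C_-$. By equivariance, $t'$ conjugates the new image of $E_-$ to the new image of $E_+$, elementwise. If the component is a single line, this holds for any conjugator between the two image lines, since both sides act by $\rho_0$.

For the base track, both maps fix $C$ and induce $\rho_0$ in all degrees, so we can take $t'=1$. When $E_-=1$ we keep $t$. Relabelling the regions by $\rho_L$ and $\rho_R$ now gives a solution with parameters $(\sigma a,b)$. ∎

**Proposition 5.4.** Let $\sigma\in\mathrm{Aut}(\mathbb M/B)$, and let $b$ be independent from $(a,\sigma a)$ over $A$. Then $(a,b)$ and $(\sigma a,b)$ satisfy the same basic formulas.

*Proof.* By symmetry it suffices to prove one implication. Let $\varphi=\exists z(U=1\wedge\neg D)$ hold for $(a,b)$, and take a witness as in proposition 5.2.

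Each conjugator in 5.2(3) has the form $q'sq$, with $q,q'$ in the groups $Q^+$ of its two sides. Here $s$ is the unique conjugator between two pairs of lines of the models. If the component is a single line, $s$ is instead some conjugator between two lines of the models.

So the witness is a word $w(a',b',u_0)$, where $a\subset a'\in Q_L$ and $b\subset b'\in Q_R$. The tuple $u_0$ consists of the elements $s$ and of line letters $\tau$.

Repeat the construction of proposition 5.3 with $\sigma=\mathrm{id}$. Use arbitrary homomorphisms $\delta:V\to C^0$ that vanish on $V_L+V_R$. On the other lines of each model, use arbitrary homomorphisms to $C^0$ that vanish on the points of that model. It follows that $U(a,b,w(a',b',u))=1$ for every $u$ that satisfies the following conditions:

- its entries satisfy the same conjugation and commutation conditions as those of $u_0$;
- its line letters satisfy the integer linear equations that $\tau$ satisfies over $V_L+V_R$, or over the points of the relevant model;
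- its line letters are congruent to $\tau$ modulo $n$-th powers, for every $n$.

Each of these conditions is positive over $Q_L\cup Q_R$. By compactness, finitely many of them imply the equations. Enlarge $a',b'$ to contain their parameters, and let $\Theta(a',b',u)$ be their conjunction. It defines a linear coset through $u_0$, in a product of lines and cosets of lines.

By corollary 2.3 there is a finite set $\Lambda$ of translations of this coset such that, for any $u\in\Theta$, if $D$ holds at $w(u\gamma)$ for all $\gamma\in\Lambda$, then it holds on all of $w(\Theta)$. These translations can be given by points of $Q_L$ and $Q_R$, transported between conjugate lines. After enlarging $a',b'$ again, the relation $u'=u\gamma$ is positive over $a',b'$.

Move $b'$ over $Aa'$ so that it is independent from $(a',\sigma a')$ over $A$. By stationarity this does not change the type of $(a,\sigma a,b)$. By proposition 5.3, applied to $\sigma$ and to $\sigma^{-1}$, the tuples $(a',b')$ and $(\sigma a',b')$ satisfy the same positive formulas.

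The positive statement
$$\exists u\ \Big(\Theta(u)\wedge\bigwedge_{\gamma\in\Lambda}U(w(u\gamma))=1\Big)$$
holds for $(a',b')$, so it holds for $(\sigma a',b')$. Suppose that $\varphi(\sigma a,b)$ fails. Then on that side we may add all the conjuncts $D(w(u\gamma))$. The resulting statement is still positive, so it holds for $(a',b')$. Hence $D$ holds on all of $w(\Theta)$, and in particular at the witness. This is a contradiction. ∎

**Theorem 5.5.** The theory of nonabelian free groups weakly eliminates imaginaries in the twist sorts, without parameters. That is, for every imaginary $e$ there is a finite tuple $g$ in the sorts $S_{p,q,m}$ and $\bar S_{p,m}$ such that
$$g\in\mathrm{acl}^{eq}(e)\qquad\text{and}\qquad e\in\mathrm{dcl}^{eq}(g).$$

*Proof.* Let $e$ be the class of $a$ under a $\emptyset$-definable equivalence relation $\sim$, and let $\sigma\in\mathrm{Aut}(\mathbb M/B)$. Choose $b\sim a$, and a tuple $\bar c$ with the type of a basis of $F$, so that $(b,\bar c)$ is independent from $(a,\sigma a)$ over $A$.

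By theorem 1.1(1), the formula $x\sim y$ is equivalent to a Boolean combination of basic formulas in $x$ and $(y,\bar c)$. Proposition 5.4 gives $\sigma a\sim b$, so $\sigma e=e$. Therefore $e\in\mathrm{dcl}^{eq}(B)$. ∎

By compactness, each definable quotient splits into finitely many definable parts. On each part, the tuples $g$ form a definable, boundedly many-valued class function that separates the classes. No constants are needed if the equivalence relation has none.

**Corollary 5.6.** No finite collection of sorts of $T^{eq}$ geometrically eliminates imaginaries, even with constants from $F$.

*Proof.* By theorem 5.5 and compactness, there is an $n\ge2$ such that every element of the given sorts is interalgebraic with a tuple from twist sorts with fewer than $n$ lines $\ell_i$. By theorem 3.3(2), $e_n$ is not interalgebraic with any such tuple. ∎
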